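\documentclass{amsart}
\usepackage{amsmath,amssymb,amsthm}

\newtheorem{thm}{Theorem}[section]
\newtheorem{cor}[thm]{Corollary}
\newtheorem{lemma}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\theoremstyle{remark}
\newtheorem{example}[thm]{Example}
\newtheorem{question}[thm]{Question}
\numberwithin{equation}{section}
\renewcommand\labelenumi{\textnormal{(\alph{enumi})}}

\newcommand\go{G^{(0)}}
\newcommand\R{\mathbf R}
\newcommand\T{\mathbf T}
\newcommand\eps{\varepsilon}
\DeclareMathOperator\dft{def}
\DeclareMathOperator\supp{supp}
\DeclareMathOperator\vol{vol}
\let\phi\varphi

\begin{document}

\title{A Gleason--Yamabe Theorem for Groupoids}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Near each unit, every locally compact Hausdorff groupoid has a proper local action by diffeomorphisms on a bundle of Euclidean balls. No Haar system, openness or countability is assumed. This extends the Gleason--Yamabe theorem to all such groupoids. The same construction gives every second countable one a faithful continuous unitary representation, even when it has no Haar system.
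\end{abstract}
\maketitle

\section{Introduction}

Every locally compact group has a Haar measure, and two basic theorems are derived from this. The group has a faithful unitary representation. It also has an open subgroup which is a Lie group modulo an arbitrarily small compact subgroup; this is the Gleason--Yamabe theorem. For groupoids the first step is missing, and since \cite{Ren} a Haar system has been taken as a hypothesis. Williams \cite{Wil} showed that for second countable groupoids the hypothesis is invariant under equivalence, and asked whether it follows from openness of the range map. Without second countability it does not \cite{Dei}. A groupoid whose range map is not open never has a Haar system \cite{Sed}, and such groupoids are common. The isotropy bundle of the circle acting on the plane is one, and there are transitive examples \cite{Bun}.

The aim of this paper is to show that the structure theory does not need the hypothesis. We prove that near each unit an \emph{arbitrary} locally compact Hausdorff groupoid acts locally, properly and smoothly on a bundle of balls, preserving a coframe (Theorem~\ref{thm-action}). The groupoid therefore has an open subgroupoid which, modulo an arbitrarily small bundle of compact groups, has no small subgroups. If the range map is open, the quotient can be taken equivalent to a continuous family groupoid, the fibrewise smooth kind used in index theory \cite{Pat}. This is Theorem~\ref{thm-main}. The construction also supplies a substitute for the regular representation: every second countable locally compact Hausdorff groupoid has a faithful representation on a continuous field of Hilbert spaces (Theorem~\ref{thm-rep}). A positive answer to Williams's question comes as a by-product (Corollary~\ref{cor-haar}).

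The closest earlier results concern special classes of groupoids. Ra\'zny \cite{Raz} proved a Gleason--Yamabe theorem for transitive groupoids with compact isotropy over a smooth base, and Kaminski \cite{Kam} proved a van Dantzig theorem in the totally disconnected setting. For a sequence of groups converging to a Lie group, N\'u\~nez-Zimbr\'on, Santos-Rodr\'iguez and Zamora \cite{NSZ}, building on Breuillard, Green and Tao \cite{BGT}, found largest small subgroups and bounded the dimensions of the quotients. This is essentially Theorem~\ref{thm-main}(a) for a group bundle over a convergent sequence. They also rescale, as we do, to obtain approximate homomorphisms into $\R^n$.

The proof has three ingredients. The first is the Gleason--Yamabe theorem for a single isotropy group, which provides an approximate action. The second is the iterated averaging of Grove, Karcher and Ruh \cite{GKR}, which Zung \cite{Zun} and Trentinaglia \cite{Tre} developed for proper groupoids with Haar systems. We can average only over one isotropy group at a time, and the results do not vary continuously from orbit to orbit. The third ingredient, Lemma~\ref{lem-glue}, deals with this. It patches the averages measurably, by a marker argument of the kind used in Borel dynamics, and then uses the Hahn--Banach theorem to make the patching continuous.

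\section{The Theorem}\label{sec-theorem}

\begin{thm}\label{thm-main}
Let $G$ be a locally compact Hausdorff groupoid, let $u\in\go$, and let $V$ be a neighborhood of $u$ in $G$. Then there are an integer $n\ge0$, an open subgroupoid $G'$ containing $u$, and a proper normal subgroup bundle $N\subset V$ of $G'$ with the following properties.
\begin{enumerate}
\item $G'/N$ is a locally compact Hausdorff groupoid with no small subgroups. Its isotropy groups are Lie groups of dimension at most $n$.
\item If $G$ has open range map, then $G'/N$ is equivalent to a continuous family groupoid whose range fibres are connected $n$-manifolds.
\end{enumerate}
\end{thm}

We write $G^v=r^{-1}(v)$, $G_v=s^{-1}(v)$, $G_X=s^{-1}(X)$ and $G|_X=r^{-1}(X)\cap G_X$. If $G'$ has unit space $U$, a \emph{normal subgroup bundle} is a union $N$ of subgroups $N_v$ of its isotropy groups, $v\in U$, with $gN_{s(g)}g^{-1}=N_{r(g)}$ for $g\in G'$. It is \emph{proper} if $N\to U$ is a proper map. A groupoid has \emph{no small subgroups} if each unit has a neighborhood containing no nontrivial subgroup of any isotropy group. Equivalence is meant as in \cite{MRW}.

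Let $B_\rho$ be the open ball of radius $\rho$ in $\R^n$, and let $B=B_1$. A \emph{smooth family} is a map $(g,t)\mapsto b_g(t)$, with $g$ in a topological space and $t$ in $\R^n$, whose derivatives in $t$ of all orders $k\ge 0$ exist and are jointly continuous. A locally compact groupoid $L$ is a \emph{continuous family groupoid} \cite{Pat} if $r:L\to L^{(0)}$ has an atlas of fibre-preserving charts $O\times B_\eps\to L$ in which the transition maps, and the left translations by elements of $L$, are smooth families.

We use the classical theorem in the following form \cite{Tao}. Given a neighborhood of the identity in a locally compact Hausdorff group, some open subgroup has a compact normal subgroup in that neighborhood with Lie quotient. In particular, a locally compact group with no small subgroups is a Lie group.

A \emph{local action} of $G$ consists of open sets $U\subset\go$ and $W\subset G|_U$ and a smooth family $(\Phi_g)_{g\in W}$ of diffeomorphisms of $\R^n$ such that
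\[
K=\{(g,t)\in W\times B:\Phi_gt\in B\}
\]
is a groupoid with unit space $U\times B$ under
\[
s(g,t)=(s(g),t),\qquad r(g,t)=(r(g),\Phi_gt),\qquad (g,\Phi_ht)(h,t)=(gh,t).
\]
It is \emph{proper} if $K$ is a proper groupoid. An \emph{invariant coframe} is a smooth family $\theta:U\times B\to GL_n(\R)$ with $\theta_{r(g)}(\Phi_gt)D\Phi_g(t)=\theta_{s(g)}(t)$ for $(g,t)\in K$. We deduce Theorem~\ref{thm-main} from the following stronger statement, which is proved in Section~\ref{sec-action}.

\begin{thm}\label{thm-action}
Let $G$, $u$ and $V$ be as in Theorem~\ref{thm-main}. For some $n\ge0$, there is a proper local action of $G$ with an invariant coframe such that $u\in U$ and $W\subset V$.
\end{thm}

\begin{proof}[Proof of Theorem~\ref{thm-main}]
Take such a local action. Let $Z$ be the quotient of $G_U\times B$ by the relations $[xg,t]=[x,\Phi_gt]$ for $(g,t)\in K$. Put $p[x,t]=r(x)$ and $Z_v=p^{-1}(v)$. The maps $t\mapsto[x,t]$, for $x\in G^v\cap G_U$, are injective, and their transition maps are smooth and have closed graphs in $B\times B$. They make $Z_v$ a Hausdorff $n$-manifold, on which $\theta$ is a coframe. The action $g[x,t]=[gx,t]$ of $G$ preserves this structure.

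For $a\in\R^n$, let $E_a$ be the partially defined time-one flow of the vector field $\theta^{-1}a$. These maps commute with $G$, and any two points of a component of $Z_v$ are joined by a composition of them. For $v\in U$, let $\zeta_v=[v,0]$, let $Z'_v$ be its component, and let $N_v$ be its stabilizer. Then $N_v$ is the stabilizer of every point of $Z'_v$. The bundle $N$ is the isotropy of $K$ over $U\times\{0\}$, so it is proper and lies in $V$.

We claim that $N_v$ has an open neighborhood $O_v$ in $G$ such that every subgroup contained in $O_v$ lies in $N$. By the inverse function theorem with parameters, there are an open neighborhood $U_0$ of $v$ and $\eps>0$ such that $E_a\zeta_{v'}=[v',e(v',a)]$ for $(v',a)\in U_0\times B_{2\eps}$, where $(v',a)\mapsto(v',e(v',a))$ is an open embedding into $U\times B$. Let $O_v$ consist of those $g\in W$ for which $(r(g),\Phi_g0)$ lies in the image of $U_0\times B_\eps$. If $g\in O_v\cap G^{v'}_{v'}$, then $g\zeta_{v'}=E_a\zeta_{v'}$ with $|a|<\eps$, and so $g^k\zeta_{v'}=E_{ka}\zeta_{v'}$. If $a\ne0$, then $\eps\le|ka|<2\eps$ for some $k$, and $g^k\notin O_v$. This proves the claim.

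(a) Let $G'=\{g\in G|_U:gN_{s(g)}g^{-1}=N_{r(g)}\}$. Suppose that $g_i\to g\in G'$. Since $N$ is proper, the group $g_iN_{s(g_i)}g_i^{-1}$ eventually lies in $O_{r(g)}$, and hence in $N$. The same holds for $g_i^{-1}$, so $G'$ is open.

Because $N$ is proper, the quotient map $G'\to G'/N$ is proper and $G'/N$ is locally compact Hausdorff \cite[I, \S10]{Bou}. Products of proper maps are proper, so the operations of $G'/N$ are continuous. The quotient map is closed, so each unit $v$ of $G'/N$ has a neighborhood whose preimage lies in $O_v$. Thus $G'/N$ has no small subgroups, and its isotropy groups are Lie groups. In each of them, $gN\mapsto\Phi_g0$ is a continuous injection of a neighborhood of the identity into $B$. This bounds the dimension.

(b) Suppose that $r$ is open. Replace $G'$ by its subgroupoid
\[
\{g\in G|_U:gZ'_{s(g)}=Z'_{r(g)}\}.
\]
Following chains of overlapping charts, we see that this subgroupoid is generated by the open set $\{g:(g,t)\in K\text{ for some }t\}$. It is therefore open, and (a) still holds.

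The proper groupoid $K$ now has open range map. Hence $Z$ is locally compact Hausdorff, the maps $G_U\times B\to Z$ and $p$ are open, and $G$ acts continuously. The action is proper: if $g[x,t]=[y,t']$ with $(x,t)$ and $(y,t')$ in a compact set, then $y^{-1}gx$ lies in a compact set because $K$ is proper. So $H=G'/N$ acts freely and properly on the open set $Z'=\bigcup_{v\in U}Z'_v$, which is the image of $G'\times B$. Consequently $Z'$ is an equivalence between $H$ and the imprimitivity groupoid $L=H\backslash(Z'*Z')$, where $*$ denotes the fibre product over $U$. (See \cite[\S2]{MRW}; countability plays no role in this construction.) The range fibre of $L$ over $Hz$ is identified with $Z'_{p(z)}$.

It remains to give charts for $L$. The map $U\times B\to Z$ is an open embedding, because $K$ is open in $G\times B$. Hence $(x,t)\mapsto(x,[x,t])$ is an open embedding into $\{(x,z):r(x)=p(z)\}$. In other words, after base change along the open map $r$, the manifolds $Z_v$ have charts that depend continuously on the base point, with transition maps $\Phi$. Openness, and continuity in a parameter, can be tested after an open surjective base change. We may therefore use on $Z$ the inverse function theorem and the theory of ordinary differential equations with continuous parameters.

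Given $z_0,z_1\in Z'_v$, write $z_1=Ez_0$ with $E$ a composition of flows. For a small neighborhood $O$ of $z_0$ and a small $\eps$, the map $(z,a)\mapsto(z,E_aEz)$ is an open embedding of $O\times B_\eps$ in $Z'*Z'$ and is a local diffeomorphism on each fibre. By equivariance the same is true on $HO\times B_\eps$. Thus $(Hz,a)\mapsto H(z,E_aEz)$ is a chart for $L$ around $H(z_0,z_1)$. In two such charts, left translation by $H(z',z)$ is the map $a\mapsto a'$ determined by $E_{a'}E'z'=E_aEz$. This is a smooth family over the pairs $(z',z)$, and hence over their classes in $L$. The case $z'=z$ shows that the charts are compatible.
\end{proof}

\section{Constructing the Local Action}\label{sec-action}

In this section $G$ is any locally compact Hausdorff groupoid. The letter $C$, and the constants implicit in $O(\cdot)$, depend only on $n$. The constants $C_k$ depend only on $n$ and $k$.

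A \emph{box} $(X,A,f)$ consists of a compact set $X\subset\go$, a compact set $A=A^{-1}$ with $X\subset A\subset G|_X$, and a continuous map $f:A\to\R^n$ with $f(g^{-1})=-f(g)$. Writing $A_R=\{g\in A:|f(g)|\le R\}$, we require for composable $g,h\in A_{100}$ that
\begin{equation}\label{eq-box}
gh\text{ is interior to $A$ in }G|_X,\qquad |f(gh)-f(g)-f(h)|<\tfrac1{100}.
\end{equation}
For a family $b$ of smooth functions on $\R^n$, let $\|b\|_k$ be the supremum of the norms of their derivatives of orders $0,\dots,k$. A \emph{near action} on the box is a smooth family
\[
\Phi_gt=t+f(g)+e_g(t)\qquad(g\in A,\ t\in\R^n)
\]
such that $|\Phi|_k:=\|e\|_k$ is finite for all $k$ and $|\Phi|_1\le\frac1{100}$. Each $\Phi_g$ is then a diffeomorphism, and both it and its inverse are $2$-Lipschitz. For $1\le\rho\le2$, consider the compact set
\[
D_\rho=\{(v,x,y,t):v\in X,\ x,y\in A_{20}\cap G^v,\ |t|\le\rho\}.
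\]
For any family $b$ we abbreviate $b_{x^{-1}y}$ to $b_{x,y}$. Put
\[
\psi_x=\Phi_{x^{-1}},\qquad J_x=D\psi_x(t),\qquad d_{x,y}(t)=\Phi_{x,y}\psi_yt-\psi_xt.
\]
The \emph{defect} $\dft_\rho\Phi$ is the maximum of $|d_{x,y}(t)|$ on $D_\rho$.

\begin{prop}\label{prop-straighten}
Given $n$, $M$ and $\eps>0$, there is $\delta>0$ with the following property. Let $\Phi$ be a near action on a box $(X,A,f)$ with
\[
|\Phi|_1\le\tfrac1{100}-\eps,\qquad|\Phi|_2\le M,\qquad\dft_\rho\Phi<\delta,
\]
where $1+\eps\le\rho\le2$, and let $V\supset A$ be open. Then there is a box $(X',A',f')$ such that $X'$ is a neighborhood of $X$ in $\go$, $A'\subset V$, $A'\cap G|_X=A$ and $f'|_A=f$. On it there is a near action $\Phi'$ with
\[
\dft_{\rho-\eps}\Phi'=0,\qquad|\Phi'|_1\le|\Phi|_1+\eps,\qquad\bigl\|\Phi'|_A-\Phi\bigr\|_1\le\eps.
\]
\end{prop}

\begin{prop}\label{prop-coframe}
There is $\eps_0>0$, depending only on $n$, such that if $\dft_{3/2}\Phi=0$ and $|\Phi|_1\le\eps_0$, then some smooth family $\theta:X\times\R^n\to GL_n(\R)$ satisfies $\theta_{s(y)}(\psi_yt)J_y=\theta_v(t)$ on $D_1$.
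\end{prop}

\begin{proof}[Proof of Theorem~\ref{thm-action}]
We may assume that $V$ is open. An open subgroup of $G_u^u$ has a quotient homomorphism $\pi$ onto a Lie group, with compact kernel contained in $V$. Identify the Lie algebra with $\R^n$. For small $\tau>0$, put
\[
A=\pi^{-1}\bigl(\exp(\tau\overline B_{300})\bigr)\subset V,\qquad f=\tau^{-1}\log\circ\,\pi,\qquad\Phi_gt=t+f(g).
\]
By the Baker--Campbell--Hausdorff formula, $(\{u\},A,f)$ is a box for small $\tau$, and $\dft_2\Phi\to0$ as $\tau\to0$. The two propositions give a new box $(X,A,f)$, with $X$ a neighborhood of $u$ and $A\subset V$, a near action $\Phi$ with $\dft_{3/2}\Phi=0$, and a family $\theta$.

Let $U$ be the interior of $X$, and let $W=\{g\in A\cap G|_U:|f(g)|<3\}$. This is open by \eqref{eq-box}. Vanishing of the defect gives $\Phi_g\Phi_ht=\Phi_{gh}t$ for $h,gh\in A_{20}$ and $|t|\le1$. In particular, units act trivially on $\overline B$. Moreover, if $t$ and $\Phi_gt$ both lie in $\overline B$, then $|f(g)|<3$. So $K$ is a groupoid. For compact $S\subset U\times B$, the set $K|_S$ is closed in $A_3\times\overline B$, so $K$ is proper. Taking $y=g^{-1}$ in Proposition~\ref{prop-coframe} shows that $\theta$ is invariant.
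\end{proof}

We prove the two propositions by successive approximation. In the next two subsections $\Phi$ is a near action with $\dft_\rho\Phi\le\sigma$, where $0<\sigma\le\frac1{100}$. For $(v,y,z,t)\in D_\rho$ we have
\begin{equation}\label{eq-move}
|\Phi_{y,z}^{-1}\psi_yt-\psi_zt|\le2\dft_\rho\Phi.
\end{equation}
Also, by \eqref{eq-box}, for $|t''-\psi_yt|\le\sigma$, $z'\in A\cap G^{s(y)}$ and $R\le12$,
\begin{equation}\label{eq-range}
|\Phi_{z'}^{-1}t''|\le R\quad\Longrightarrow\quad yz'\in A_{R+3}.
\end{equation}
For compact $T\subset X$, let $T^{[R]}$ be the compact set $r(A_R\cap G_T)$. For $o\in X$, put
\[
S_o=\{g\in A_{41}:s(g)\in o^{[28]}\}.
\]
If $(v,x,y,t)\in D_\rho$ and $v\in o^{[7]}$, then $x^{-1}y\in S_o$.

\subsection{Averaging on One Orbit}

Fix $o\in X$. Normalize left Haar measure on $G_o^o$ so that the compact neighborhood $G_o^o\cap A_1$ has mass one. For $v\in X$ in the orbit of $o$, let $\mu^v$ be the translate of this measure to $G_o^v$. Then $g\mu^{s(g)}=\mu^{r(g)}$. If $z,z'\in A_{50}\cap G_o^v$ and $|f(z)-f(z')|\le\frac12$, then $z^{-1}z'\in A_1$. Hence $\mu^v(A_{50})\le C$.

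Choose a smooth function $w:\R^n\to[0,1]$ which is $1$ on $B_{11}$ and $0$ off $B_{12}$, and a smooth function $\kappa\ge\frac12$ on $\R$ with $\kappa(a)=a$ for $a\ge1$. Let $\eta=\min(1,(50-|f|)_+)$. Its extension by zero is continuous on $G|_X$. For $t\in\R^n$, define
\[
\Omega(v,t)=\int w(\Phi_z^{-1}t)\eta(z)\,d\mu^v(z),\qquad
dm_{v,t}(z)=\frac{w(\Phi_z^{-1}t)\eta(z)}{\kappa(\Omega(v,t))}\,d\mu^v(z).
\]
For continuous $h$, the function $\int h(g,z,t)\,dm_{s(g),t}(z)$ is continuous on $S_o\times\R^n$. Indeed, a choice of $z_0\in A_{28}\cap G_o^{s(g)}$ turns it into an integral over $G_o^o$ that is continuous in $(g,z_0,t)$, and the pairs $(g,z_0)$ form a compact set mapping onto $S_o$.

\begin{lemma}\label{lem-average}
Let $(v,x,y,t)\in D_\rho$ with $v\in o^{[7]}$. Then $y\,m_{s(y),\psi_yt}$ is a probability measure on $A_{20}\cap G_o^v$. It is within $C\dft_\rho\Phi$, in norm, of a probability measure $m$ on that set which is independent of $x$ and $y$.
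\end{lemma}

\begin{proof}
By \eqref{eq-range}, the measure is a multiple of $w(\Phi_{y,z}^{-1}\psi_yt)1_{A_{20}}(z)\,d\mu^v(z)$. Take $z_0\in A_7\cap G_o^v$. By \eqref{eq-move}, this density is $1$ on $z_0(G_o^o\cap A_1)$. So $\Omega(s(y),\psi_yt)\ge1$, and we have a probability measure. Let $m$ be the normalization of $w(\psi_zt)1_{A_{20}}(z)\,d\mu^v(z)$, and use \eqref{eq-move} again.
\end{proof}

\subsection{Patching the Orbits}

The next lemma takes the place of a Haar system. It says that a linear equation which can be solved approximately on each orbit can be solved approximately by a continuous family, with comparable bounds. Let $F$ be $\R^n$ or $M_n(\R)$, and let $\eps>0$. For an $F$-valued family $b$, consider the function
\[
Q(b)(v,x,y,t)=c+\sum_{p,q\in\{v,x,y\}}L_{pq}\,b_{p,q}(\psi_qt)
\]
on $D_\rho$. Here $c:D_\rho\to F$ and the nine coefficients $L_{pq}:D_\rho\to\operatorname{End}F$ are continuous, with $|c|\le\eps$ and $\|L_{pq}\|\le2$.

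\begin{lemma}\label{lem-glue}
Let $\Lambda_0\le\Lambda_1\le\cdots$ be constants. Suppose that for each $o\in X$ there is a continuous map $\beta:S_o\times\R^n\to F$, smooth in $t$ and with $\|\beta\|_k\le\Lambda_k$ for all $k$, such that at each point of $D_\rho$ with $v\in o^{[7]}$ we have
\[
|Q(\beta)|\le\sigma\eps,\qquad|\beta_{x,y}|\le\eps\ \text{ on }\ \psi_yt+\overline B_{2\sigma}.
\]
Then there is a smooth family $b:A\times\R^n\to F$ such that $|Q(b)|\le C\sigma\eps$ on $D_\rho$ and
\[
\|b\|_0\le2\eps,\qquad\|b\|_k\le C_k(\Lambda_k+\sigma^{-k}\Lambda_{k-1})\quad(k\ge1).
\]
\end{lemma}

\begin{proof}
Fix a smooth probability density supported in $B$, and let $\omega$ be its dilate supported in $B_\sigma$.

\emph{Step 1: extension from one orbit.} Fix $o$ and its $\beta$. Choose finitely many points $g_j\in S_o$ and continuous functions $\alpha_j\ge0$ on $A$, whose sum is at most $1$ and equals $1$ on $S_o$, such that $|\beta_g-\beta_{g_j}|\le\sigma\eps$ on $B_{25}$ whenever $g\in S_o$ and $\alpha_j(g)>0$. Let $\chi_j$ be the convolution of $\omega$ with the indicator function of
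\[
\{t:|\beta_{g_j}|\le2\eps\text{ on }t+\overline B_\sigma\},
\]
and put $b^o_g=\sum_j\alpha_j(g)\chi_j\beta_{g_j}$. Then $\|b^o\|_0\le2\eps$, so $|Q(b^o)|\le37\eps$ everywhere.

At a point of $D_\rho$ with $v\in o^{[7]}$, we have $\chi_j(\psi_qt)=1$ whenever $\alpha_j(p^{-1}q)>0$. Hence $|Q(b^o)|\le19\sigma\eps$ there. By compactness, $o$ has a compact neighborhood $R_o$ in $X$ such that $|Q(b^o)|<20\sigma\eps$ whenever $v\in R_o^{[7]}$. Finitely many of these sets cover $X$. Call them $R_1,\dots,R_I$, with corresponding families $b^1,\dots,b^I$. We have no bound on $I$, and the constants below do not depend on it.

\emph{Step 2: a measurable partition of unity.} Let $\Delta$ be the simplex of probability vectors in $\R^I$, with the $\ell^1$ distance, and let $Y=X\times\overline B_{25}$. Let $P$ be the compact set of tuples $(v,x,y,t,t',t'')$ with $(v,x,y,t)\in D_\rho$, $|t'-\psi_vt|\le\sigma$ and $|t''-\psi_yt|\le\sigma$. For $\phi:Y\to\Delta$, define a function on $P$ by
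\[
\mathcal E(\phi)=|\phi(v,t')-\phi(s(y),t'')|_{\ell^1}
+\eps^{-1}\sum_i\phi_i(v,t')\,|Q(b^i)(v,x,y,t)|.
\]
It is at most $39$. Given a Radon probability measure $\nu$ on $P$, we construct a Borel map $\phi$ with $\int\mathcal E(\phi)\,d\nu\le C\sigma$.

Let $\nu_X$ be the distribution of $v$. By inner regularity, choose successively compact sets
\[
T_i\subset R_i\setminus\bigcup_{j<i}T_j^{[1]}
\]
that omit less than $\sigma/I$ of the $\nu_X$-measure of the set on the right. Then $\bigcup_iT_i^{[1]}$ has measure more than $1-\sigma$, and no element of $A_1$ joins $T_i$ to $T_j$ for $i\ne j$. On $Y$ put
\[
a_i(v,t)=\max\bigl\{(4-|\Phi_z^{-1}t|)_+:z\in A\cap G^v,\ s(z)\in T_i\bigr\},
\]
with $\max\emptyset=0$. This function is upper semicontinuous. At each point of $Y$, at most $C$ of the $a_i$ are nonzero. Indeed, if $z_i$ attains a nonzero maximum, then $|f(z_i)-t|\le4.01$, while $z_i^{-1}z_j\notin A_1$ forces $|f(z_i)-f(z_j)|>0.99$.

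At a point of $P$, \eqref{eq-move} and \eqref{eq-range} show that $a_i(s(y),t'')$ and $a_i(v,t')$ are both within $4\sigma$ of
\[
\max\bigl\{(4-|\psi_zt|)_+:z\in A_{20}\cap G^v,\ s(z)\in T_i\bigr\}.
\]
If $v\in T_i^{[1]}$, this maximum is at least $0.99$. Also $a_i(v,t')>0$ implies $v\in R_i^{[7]}$, by \eqref{eq-range}. Let $\phi=a/\sum_ia_i$, and let $\phi$ be a fixed vertex of $\Delta$ where the sum vanishes. Then $\mathcal E(\phi)\le C\sigma$ whenever $v\in\bigcup_iT_i^{[1]}$, which gives the bound on the integral.

\emph{Step 3: a continuous partition of unity.} Push $\nu$ forward to $Y$ by $(v,t')$ and by $(s(y),t'')$. The Borel map $\phi$ can be approximated in $L^1$ of these two Radon measures by continuous maps into $\R^I$, and hence, after projecting to $\Delta$, by continuous maps into $\Delta$. So there is a constant $C$ such that for every $\nu$ some \emph{continuous} $\phi$ satisfies $\int\mathcal E(\phi)\,d\nu<C\sigma$.

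Since $\mathcal E$ is pointwise convex in $\phi$, the functions in $C(P,\R)$ that dominate $\mathcal E(\phi)$ for some continuous $\phi$ form a convex set. If this set missed the open convex set $\{h:h<C\sigma\}$, the Hahn--Banach theorem would separate the two by a probability measure, contrary to what we just proved. Hence there is a continuous $\phi$ with $\mathcal E(\phi)<C\sigma$ on all of $P$.

Extend $\phi$ to $X\times\R^n$ by radial retraction, convolve with $\omega$ in $t$, and call the result $\phi$ again. Its derivatives of order $k$ have $\ell^1$ norm at most $C_k\sigma^{-k}$, and on $D_\rho$
\[
|\phi(v,\psi_vt)-\phi(s(y),\psi_yt)|_{\ell^1}\le C\sigma,\qquad
\sum_i\phi_i(v,\psi_vt)\,|Q(b^i)|\le C\sigma\eps.
\]
Put $b_g(t)=\sum_i\phi_i(s(g),t)\,b^i_g(t)$. Since $\|b^i\|_0\le2\eps$, we obtain $\|b\|_0\le2\eps$ and
\[
Q(b)=\sum_i\phi_i(v,\psi_vt)\,Q(b^i)+O(\sigma\eps)=O(\sigma\eps).
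\]
The bounds on the derivatives follow from the Leibniz rule.
\end{proof}

\subsection{The Iteration}

\begin{lemma}\label{lem-step}
Let $0<\sigma\le\frac1{100}$, $0<\delta\le\sigma^4$ and $1+6\sigma\le\rho\le2$. Let $\Phi$ be a near action with $|\Phi|_2\le\sigma^{-2}$ and $\dft_\rho\Phi\le\delta$. Then there is a smooth family $b$ with $\dft_{\rho-6\sigma}(\Phi+b)\le C\sigma\delta$ and
\begin{gather*}
\|b\|_0\le C\delta,\qquad\|b\|_1\le C\sigma,\qquad\|b\|_2\le C\sigma^{-2},\\
\|b\|_k\le C_k\bigl(|\Phi|_k+(\sigma^{-1}+|\Phi|_{k-1})^{C_k}\bigr)\qquad(k\ge2).
\end{gather*}
\end{lemma}

\begin{proof}
We work at points of $D_{\rho-\sigma}$. The function $d_{x,y}$ is at most $\sigma^4$ on $\overline B_\rho$, and its second derivative is $O(\sigma^{-2})$. Taylor's formula with an increment of length $\sigma^3$ gives $Dd_{x,y}(t)=O(\sigma)$. That is,
\begin{equation}\label{eq-jac}
D\Phi_{x,y}(\psi_yt)=J_xJ_y^{-1}+O(\sigma).
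\end{equation}
For a family $b$, put $d^{\,b}_{x,y}=d_{x,y}(t)+b_{x,y}(\psi_yt)$ and
\[
Q(b)=d^{\,b}_{x,y}+J_xJ_y^{-1}d^{\,b}_{y,v}-d^{\,b}_{x,v}.
\]
This has the form required in Lemma~\ref{lem-glue}, with $|c|\le4\delta$.

For $o\in X$ and $g\in S_o$, define
\[
\beta_g(t)=\int\bigl(\Phi_{gz}\Phi_z^{-1}t-\Phi_gt\bigr)\,dm_{s(g),t}(z).
\]
The integrand is at most $1$ in norm, and $\mu^{s(g)}(A_{50})\le C$. In the $k$th derivative of a composite or an inverse, $k\ge2$, the derivatives of order $k$ occur linearly, with coefficients controlled by the first derivatives. Hence $\|\beta\|_1\le C$ and
\[
\|\beta\|_k\le C_k\bigl(|\Phi|_k+(1+|\Phi|_{k-1})^{C_k}\bigr)\qquad(k\ge2).
\]

Suppose that $v\in o^{[7]}$ and $z\in A_{20}\cap G^v$. By \eqref{eq-jac} and Taylor's formula, whose remainders are $O(\sigma^{-2}\delta^2)=O(\sigma\delta)$,
\begin{align*}
\Phi_{y,z}^{-1}\psi_yt&=\psi_zt-J_zJ_y^{-1}d_{y,z}+O(\sigma\delta),\\
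\Phi_{x,z}\Phi_{y,z}^{-1}\psi_yt&=\psi_xt+d_{x,z}-J_xJ_y^{-1}d_{y,z}+O(\sigma\delta).
\end{align*}
Let $m$ be as in Lemma~\ref{lem-average}, and put $\bar d_x=\int d_{x,z}(t)\,dm(z)$. Integrating the second line gives
\[
d^{\,\beta}_{x,y}=\bar d_x-J_xJ_y^{-1}\bar d_y+O(\sigma\delta).
\]
Thus $\beta_{x,y}(\psi_yt)=O(\delta)$. In $Q(\beta)$ the terms $\bar d$ cancel, so $Q(\beta)=O(\sigma\delta)$.

If $|t|\le\rho-5\sigma$, then $\psi_yt+\overline B_{2\sigma}\subset\psi_y(\overline B_{\rho-\sigma})$. So Lemma~\ref{lem-glue} applies on $D_{\rho-5\sigma}$ with $\eps=C\delta$. It yields $b$ with $Q(b)=O(\sigma\delta)$ and with the stated bounds for $k=0$ and $k\ge2$. The bound for $k=1$ follows from those for $k=0$ and $k=2$, as in the first paragraph.

Let $\Phi'=\Phi+b$. On $D_{\rho-5\sigma}$ we have $\Phi'_{y,v}\psi_vt=\psi_yt+d^{\,b}_{y,v}$, and likewise for $x$. One more use of \eqref{eq-jac} and Taylor's formula gives
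\[
\Phi'_{x,y}\Phi'_{y,v}\psi_vt-\Phi'_{x,v}\psi_vt=Q(b)+O(\sigma\delta)=O(\sigma\delta).
\]
Finally, $|d_{v,v}|\le\delta$ implies $|\psi_v^{-1}t-t|\le4\delta$ on $\overline B_\rho$. Hence $\psi_v(\overline B_{\rho-5\sigma})$ contains $\overline B_{\rho-6\sigma}$, and the bound on the defect follows.
\end{proof}

\begin{proof}[Proof of Proposition~\ref{prop-straighten}]
Let $C$ be the constant of Lemma~\ref{lem-step}. Choose $0<\tau\le\frac12$ with $(1+C)\tau^2\le1$. Then choose $0<\sigma_0\le\frac1{100}$ with
\[
\sigma_0^{-2}\ge M,\qquad C\sigma_0\le\tau^4,\qquad(12+2C)\sigma_0\le\eps,
\]
and put $\delta=\sigma_0^4$.

We first enlarge the box. By \eqref{eq-box} there is a compact symmetric set $\tilde A\subset V$ which is a neighborhood of $A_{100}A_{100}$ in $G$ and satisfies $\tilde A\cap G|_X=A$. Extend $f$ continuously to $\tilde A$ and antisymmetrize it. The closed convex hull of $\{e_g:g\in A\}$ in the Fr\'echet space $C^\infty(\R^n,\R^n)$ is compact and metrizable, and so is a retract of the Hilbert cube \cite{Dug}. By Tietze's theorem, $g\mapsto e_g$ extends to $\tilde A$ with values in this hull. This extends $\Phi$ without increasing any $|\Phi|_k$. Let $A'=\tilde A\cap G|_{X'}$, where $X'\subset\tilde A$ is a compact neighborhood of $X$ in $\go$. If $X'$ is small enough, then \eqref{eq-box} and $\dft_\rho\Phi<\delta$ hold on $A'$. Otherwise a net of counterexamples would cluster at a counterexample over $X$.

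Put $\sigma_j=\sigma_0\tau^j$, $\delta_0=\delta$, $\delta_{j+1}=C\sigma_j\delta_j$, $\rho_0=\rho$ and $\rho_{j+1}=\rho_j-6\sigma_j$. Then $\delta_j\le\sigma_j^4$ and $\rho_j\ge\rho-\eps$. Starting with the extended near action $\Phi^0$, Lemma~\ref{lem-step} gives near actions $\Phi^{j+1}=\Phi^j+b^j$ with
\[
|\Phi^j|_2\le\sigma_j^{-2},\qquad\dft_{\rho_j}\Phi^j\le\delta_j,\qquad\sum_j\|b^j\|_1\le\eps.
\]
By induction on $k$, the last estimate of that lemma shows that $|\Phi^j|_k$ and $\|b^j\|_k$ grow at most geometrically in $j$. On the other hand, $\|b^j\|_0\le C\delta_j$ decays faster than any geometric sequence. The interpolation inequality
\begin{equation}\label{eq-interp}
\|b\|_k\le C_k\|b\|_0^{1/2}\|b\|_{2k}^{1/2}
\end{equation}
now shows that $\sum_jb^j$ converges in every norm $\|\cdot\|_k$. Take $\Phi'=\lim_j\Phi^j$.
\end{proof}

\begin{proof}[Proof of Proposition~\ref{prop-coframe}]
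Here $\psi_vt=t$ and $\Phi_{y,z}^{-1}\psi_yt=\psi_zt$ for $|t|\le\frac32$. Let $\theta$ be a smooth family of matrices with every $\|\theta\|_k$ finite. Suppose that its error $c=\theta_{s(y)}(\psi_yt)J_y-\theta_v(t)$ is at most $\eps$ on $D_\rho$, where $\rho\le\frac32$. The error of $\theta+b|_X$ is
\[
Q(b)=c+b_{y,y}(\psi_yt)J_y-b_{v,v}(\psi_vt).
\]
For $o\in X$ and $g\in S_o$, put
\[
\beta_g(t)=\int\bigl(\theta_o(\Phi_z^{-1}t)\,D(\Phi_z^{-1})(t)-\theta_{s(g)}(t)\bigr)\,dm_{s(g),t}(z).
\]
If $v\in o^{[7]}$, Lemma~\ref{lem-average} and the chain rule give
\[
(\theta_{s(y)}+\beta_{x,y})(\psi_yt)\,J_y=\int\theta_o(\psi_zt)J_z\,dm(z).
\]
The right side is independent of $x$ and $y$, and is within $\eps$ of $\theta_v(t)$. So $Q(\beta)=0$ and $|\beta_{x,y}(\psi_yt)|\le4\eps$. Apply Lemma~\ref{lem-glue} on $D_{\rho-5\sigma}$. We obtain $\theta'=\theta+b|_X$ with error at most $C\sigma\eps$ there, and with
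\[
\|b\|_0\le8\eps,\qquad\|b\|_k\le C'_k\bigl(\|\theta\|_k+\sigma^{-k}\|\theta\|_{k-1}\bigr),
\]
where $C'_k$ depends only on $n$, $k$ and $\Phi$.

Start with the constant identity matrix, whose error on $D_{3/2}$ is at most $\eps_0$. Iterate with $\sigma_j=2^{-j}\sigma_0$, where $\sigma_0\le\frac1{100}$ and $C\sigma_0\le\frac12$. The radii stay above $1$. As before, the errors decay faster than any geometric sequence while each higher norm grows at most geometrically. By \eqref{eq-interp}, the iterates converge in every norm. The limit has no error on $D_1$ and is within $16\eps_0$ of the identity matrix. It is invertible if $\eps_0<\frac1{16}$.
\end{proof}

\section{Examples and Comments}

\subsection{Representations without a Haar System}

A Haar system gives a regular representation on the continuous field of Hilbert spaces $L^2(G^v)$; see \cite{Bos}. The next result supplies a replacement, in the spirit of the Gelfand--Raikov theorem, when the range map need not be open.

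\begin{thm}\label{thm-rep}
Every second countable locally compact Hausdorff groupoid $G$ has a faithful continuous unitary representation on a continuous field of Hilbert spaces. It can be chosen so that, for each unit $u$ and each neighborhood $V$ of $u$ in $G$, some continuous section $\xi$ has $\xi(u)\ne0$ and $\langle g\xi(s(g)),\xi(r(g))\rangle=0$ for all $g\notin V$.
\end{thm}

The spaces $L^2(Z_v)$ are natural candidates, but they need not form a continuous field, because a translate of a continuous section need not extend to nearby fibres. We use Proposition~\ref{prop-straighten} to add the missing sections.

\begin{proof}
The second assertion implies faithfulness. By taking a countable direct sum, it suffices to treat one pair $(u,V)$, with $V$ open.

For a disjoint union $X$ of finitely many compact sets $X_i\subset\go$, let $G[X]$ be the blow-up of $G$ to $X$ as in \cite{Wil}. Its elements are the triples $(i',g,i)$ with $r(g)\in X_{i'}$ and $s(g)\in X_i$. An \emph{atlas} is such an $X$, a box $(X,A,f)$ in $G[X]$, and a near action with $|\Phi|_1<\frac1{100}$ and $\dft_\rho\Phi=0$ for some $\rho>1$. We also require that $(1,g,1)\in A$ imply $g\in V$. As in Section~\ref{sec-theorem}, an atlas gives manifolds $Z_v$, with a chart $B\to Z_v$ for each pair $(x,i)$ with $x\in G^v$ and $s(x)\in X_i$. The groupoid $G$ acts by diffeomorphisms, and hence unitarily on the spaces of square-integrable half-densities.

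A real function $a\in C_c(\operatorname{int}X_i\times B)$ defines a section $\xi(v)=a(v,t)|dt|^{1/2}$ in the chart $(v,i)$, with $\xi=0$ off $X_i$. Call $\xi$ \emph{basic} if $\|\xi(v)\|\le1$ for all $v$. For two such sections, and $\hat g=(i',g,i)$, we have
\begin{equation}\label{eq-coeff}
\langle g\xi(s(g)),\xi'(r(g))\rangle
=\int a(s(g),t)\,a'(r(g),\Phi_{\hat g}t)\,|\det D\Phi_{\hat g}(t)|^{1/2}\,dt
\end{equation}
if $\hat g\in A$, and the left side is zero unless $\hat g\in A_3$. It is therefore continuous on $G$. Let $\mathcal P_m$ be the convex hull of the matrix functions
\[
k_{jl}(g)=\langle g\xi_j(s(g)),\xi_l(r(g))\rangle\qquad(1\le j,l\le m),
\]
where $\xi_1,\dots,\xi_m$ are basic sections of some atlas and $\xi_1$ is defined using $X_1$. For $k\in\mathcal P_m$, the entry $k_{11}$ vanishes off $V$. The proof of Theorem~\ref{thm-action} gives an element of $\mathcal P_1$ with $k_{11}(u)=1$.

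\emph{Claim.} Let $k\in\mathcal P_m$, $j\le m$ and $\eps>0$, and let $S\subset G$ be compact. There are compact sets $S_{m+1},\dots,S_{m'}$ covering $S$, and $k'\in\mathcal P_{m'}$ whose first $m\times m$ entries are uniformly within $\eps$ of those of $k$, such that
\begin{equation}\label{eq-close}
k'_{jj}(s(g))-2k'_{jl}(g)+k'_{ll}(r(g))<\eps\qquad(m<l\le m',\ g\in S_l).
\end{equation}

For a single atlas, the left side is $\|g\xi_j(s(g))-\xi_l(r(g))\|^2$, which is at most $4$. By continuity of \eqref{eq-coeff}, we can choose the $S_l$ so small that two conditions hold in each of the finitely many atlases making up $k$. First,
\[
\|g\xi_j(s(g))-g'\xi_j(s(g'))\|^2\le\eps/4\qquad(g,g'\in S_l,\ r(g)=r(g')).
\]
Second, either $\xi_j$ vanishes on $s(S_l)$, or $s(S_l)$ lies in the set $X_i$ used to define $\xi_j$. Since \eqref{eq-close} is linear in $k'$, we may now assume that $k$ comes from one atlas. When $\xi_j$ vanishes on $s(S_l)$ we take $\xi_l=0$, and we ignore these $l$.

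By the separation argument in Lemma~\ref{lem-glue}, it is enough to obtain \eqref{eq-close} on average with respect to a given probability measure $\nu$ on $\bigsqcup_lS_l$. Choose Borel sections $g_l$ of $r:S_l\to r(S_l)$. By Lusin's theorem, they are continuous on compact sets $T_l$ such that $\bigsqcup_l\{g\in S_l:r(g)\notin T_l\}$ has measure less than $\eps/16$. The arrows $g_l(v)$ define a proper homomorphism
\[
G\Bigl[X\sqcup\bigsqcup_lT_l\Bigr]\to G[X]
\]
which is the identity on $G[X]$ and sends the unit $v\in T_l$ to $s(g_l(v))\in X_i$. Pull the box and the near action back along it. In the resulting atlas the chart $(v,l)$ coincides with the chart $(g_l(v),i)$. So the function $a_l(v,t)=a_j(s(g_l(v)),t)$ on $T_l\times B$ represents the vector $g_l(v)\xi_j(s(g_l(v)))$. With this choice the left side of \eqref{eq-close} is at most $\eps/4$ when $r(g)\in T_l$.

Now apply Proposition~\ref{prop-straighten} in the blow-up of $G$ to $X\sqcup\bigsqcup_l\go$. It enlarges each $T_l$ to a compact neighborhood, and changes $\Phi$ on the old box by as little as we please in $\|\cdot\|_1$. The integrals \eqref{eq-coeff} therefore change uniformly little. Extend $a_l$ by Tietze's theorem, and divide by the norm where that exceeds $1$, to obtain a basic section $\xi_l$. We can thus arrange that the old entries move by less than $\eps$, and that the left side of \eqref{eq-close} is at most $\eps/2$ when $r(g)\in T_l$. Its $\nu$-average is then less than $\eps$. This proves the claim.

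Apply the claim repeatedly with $\eps=4^{-1},4^{-2},\dots$, in such a way that each pair $(j,S)$, with $S$ from a compact exhaustion of $G$, is treated infinitely often. The entries converge uniformly to continuous functions $k_{jl}$, $j,l\ge1$. Moreover $k_{11}(u)>0$, and $k_{11}$ vanishes off $V$. The formula $\langle x\xi_j,y\xi_l\rangle=k_{jl}(y^{-1}x)$ defines a positive semidefinite form on the span of the formal symbols $x\xi_j$, $x\in G^v$. Let $\mathcal H_v$ be the associated Hilbert space. The groupoid $G$ acts unitarily by left multiplication. By \eqref{eq-close}, each $x\xi_j$ is a limit of vectors $v\xi_l$. Hence the sections $v\mapsto v\xi_l$ are total in every fibre, and they define a continuous field. Their coefficients $k_{jl}$ are continuous, so the representation is continuous.
\end{proof}

\subsection{Haar Systems}

When the range map is open, the invariant coframe gives invariant volumes on the manifolds $Z_v$. These can be transferred to $G$, in the direction opposite to the averaging in \cite{Wil}. This yields the statement asked about in \cite{Wil} and conjectured in \cite{Dei}.

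\begin{cor}\label{cor-haar}
A second countable locally compact Hausdorff groupoid with open range map has a Haar system.
\end{cor}

The transfer uses the following lemma, whose proof follows Michael's selection argument \cite{Mic}.

\begin{lemma}\label{lem-select}
Let $G$ be as in the corollary. Let $Z$ be a second countable, locally compact Hausdorff, proper $G$-space, with moment map $p$ and orbit map $q$. Let $Z_0\subset Z$ be open and relatively compact, and let $S\subset q(Z_0)$ be compact. Then there are probability measures $m^z$ on $\{x\in G^{p(z)}:x^{-1}z\in\overline Z_0\}$, for $z\in q^{-1}(S)$, such that $m^{gz}=g\,m^z$ and $z\mapsto m^z(F)$ is continuous for $F\in C_c(G)$.
\end{lemma}

\begin{proof}
By a \emph{choice} we mean an equivariant family of probability measures $m^z$ on $\{x:x^{-1}z\in Z_0\}$, with no continuity required. Each orbit meeting $Z_0$ carries a choice, obtained by averaging a point mass over a compact stabilizer. By properness, $z\mapsto m^z(F)$ is continuous and compactly supported on each orbit.

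Let $m$ be a choice on the orbit of $z_0$, let $F_1,\dots,F_k\in C_c(G)$, and extend $z\mapsto m^z(F_i)$ to $h_i\in C_c(Z)$. We claim that, given $\eps>0$, every sufficiently nearby orbit carries a choice $m'$ with $|m'^z(F_i)-h_i(z)|\le\eps$ throughout that orbit. Since $q$ is open, it suffices to consider orbits of points $z_j\to z_0$. Since $r$ is open, there are finitely supported probability measures $\mu_j$ on $\{x:x^{-1}z_j\in Z_0\}$ converging weakly to $m^{z_0}$. Then
\[
\sup_{s(g)=p(z_j)}|(g\mu_j)(F_i)-h_i(gz_j)|\to0,
\]
because by properness both terms vanish unless $g$ lies in a fixed compact set. Averaging $\mu_j$ over the stabilizer of $z_j$ proves the claim.

Now let $(F_i)\subset C_c(G)$ be dense in $C_0(G)$. We construct choices $m_k$ on $q^{-1}(S)$ and functions $h_{k,i}\in C_c(Z)$, $i\le k$, such that on $q^{-1}(S)$
\[
|m_k^z(F_i)-h_{k,i}(z)|\le2^{-k-1},\qquad|h_{k+1,i}-h_{k,i}|\le2^{-k}.
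\]
Start with any choice $m_0$. Given $m_k$, apply the claim on each orbit to $F_1,\dots,F_{k+1}$ with $\eps=2^{-k-2}$. Shrink each of the resulting neighborhoods so that $|h_i-h_{k,i}|\le2^{-k}$ over it for $i\le k$. Patch the choices and the functions $h_i$ with one finite partition of unity on $S$. The measures $m_k^z$ converge weakly, and their limits have the required properties.
\end{proof}

\begin{proof}[Proof of Corollary~\ref{cor-haar}]
Given a unit $u$ and an open neighborhood $V$, take $Z$ as in the proof of Theorem~\ref{thm-main}. The coframe defines $G$-invariant volumes $\vol_v$ on the $Z_v$. If $h\in C_c(Z)$ is supported near $[x_0,t_0]$, then
\[
\vol_{r(x)}(h)=\int_Bh([x,t])\,|\det\theta_{s(x)}(t)|\,dt
\]
for all $x$ near $x_0$. Since $r$ is open, it follows by a partition of unity that $v\mapsto\vol_v(h)$ is continuous for every $h\in C_c(Z)$.

Let $Z_0$ be an open neighborhood of $\zeta_u$ with compact closure in $U\times B\subset Z$. Take $c\ge0$ in $C_c(q(Z_0))$ with $c(q(\zeta_u))>0$, and apply Lemma~\ref{lem-select} with $S=\supp c$. Then
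\[
\lambda^v(F)=\int_{Z_v}c(q(z))\,m^z(F)\,d\vol_v(z)\qquad(F\in C_c(G))
\]
is an invariant continuous system of measures on the fibres $G^v$, because the integrand is continuous and is supported in $(\supp F)\overline Z_0$. For $z=[u,t]$ the measure $m^z$ is carried by $W$. Hence $\lambda^u(V)>0$, and so $\lambda^v(V)>0$ for $v$ near $u$.

Let $V$ run through a countable base. We obtain countably many systems such that, for each unit $v$ and each neighborhood $V$ of $v$, one of them has $\lambda^v(V)>0$. Their sum with sufficiently small positive coefficients is an invariant continuous system with $v\in\supp\lambda^v$ for all $v$. By invariance, $\supp\lambda^v=G^v$.
\end{proof}

\subsection{The Form of the Theorem}

Theorem~\ref{thm-main} is local in the unit space, does not assert that $N$ has open range map, and gives smoothness only up to equivalence. All three features are forced, already for compact group bundles with Haar systems.

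\begin{example}
Let $G$ be the bundle over the circle with fibre $\T^{\mathbf Z}$ and with the shift as monodromy. Its fibres are connected, so $G$ is the only open subgroupoid containing every unit. Suppose that $N$ is a closed subgroup bundle and $G/N$ has no small subgroups. In a local trivialization, the absence of small subgroups gives both $N_v\subset N_{v'}$ and $N_{v'}\subset N_v$ for $v'$ near $v$. So $N_v$ is shift invariant. Its annihilator is a finitely generated, shift invariant subgroup of $\bigoplus_{\mathbf Z}\mathbf Z$, and is therefore zero. Hence $N=G$.
\end{example}

\begin{example}
Choose subgroups $F_k\subset\T^{\mathbf N}$ of prime order converging to $\T^{\mathbf N}$ in the Hausdorff metric. They form a compact group bundle over $\mathbf N\cup\{\infty\}$ with open range map. Take $u=\infty$ and let $V$ be small. Then $N_k$ is trivial for large $k$, while $N_\infty$ is infinite. So $N$ does not have open range map. The finite fibres of $G'/N$ accumulate at a torus of positive dimension, so $G'/N$ is not itself a continuous family groupoid.
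\end{example}

Theorems~\ref{thm-action} and~\ref{thm-rep} give arbitrary groupoids two properties that pass to closed subgroupoids. We have not been able to decide whether there is a common explanation.

\begin{question}
Is every second countable locally compact Hausdorff groupoid isomorphic to a closed subgroupoid of one with a Haar system?
\end{question}

\end{document}
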